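\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amsfonts, amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\mx}{\mathcal{X}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\mr}{\mathcal{R}}
\newcommand{\mv}{\mathcal{V}}
\newcommand{\mw}{\mathcal{W}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\smallavg}[1]{\langle #1 \rangle}

\numberwithin{equation}{section}

\begin{document}
\title[Wilson loop expectations to all orders in $1/N$]{Wilson loop expectations in $SU(N)$ lattice gauge theory to all orders in $1/N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article proves the $1/N$ expansion for Wilson loop expectations in $SU(N)$ and $U(N)$ lattice gauge theory on $\zz^d$, to all orders, in an explicit interval of couplings that does not depend on the order. The coefficients are absolutely convergent sums over string trajectories, and the error after $k$ terms is $O(C^{k}(2k)!\,N^{-2k})$, uniformly in the volume. For $SU(N)$, both this error bound and the length of the interval, which is of order $1/d$, are optimal up to the values of the constants. The main step is to show that the partition function has no zeros in a complex region that is independent of $N$. This also gives the area law and the exponential decay of correlations, with rates that are independent of $N$.
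\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Lattice gauge theories were proposed by Wilson~\cite{wilson} as well defined approximations of quantum Yang--Mills theories. Their basic observables are the Wilson loop variables, the traces of products of edge matrices along closed paths. At about the same time, 't Hooft~\cite{thooft} predicted that if the gauge group is $SU(N)$ or $U(N)$ and the coupling is scaled suitably with $N$, then expectations in such theories have an expansion in powers of $1/N^2$, whose terms are organized by the genus of a surface.

Chatterjee~\cite{chatterjee} identified the leading term for strongly coupled $SO(N)$ lattice gauge theory as a sum over trajectories in a string theory on the lattice. The higher terms were obtained by Chatterjee and Jafarov~\cite{cj} for $SO(N)$, and by Jafarov~\cite{jafarov} for $SU(N)$. In these two papers, the expansion to order $k$ is proved when the inverse coupling strength satisfies $|\beta|\le \beta_0(d,k)$. The thresholds produced by the proof in \cite{jafarov} decay doubly exponentially in $k$. Thus there is no fixed $\beta\ne 0$ at which that proof gives the whole expansion.

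The main goal of this paper is to prove the whole expansion in a fixed interval $|\beta|<\beta_0(d)$, where $\beta_0(d)=1/(16d-24)$ for $d\ge 3$ and $\beta_0(2)=1/12$. The result is an inequality that holds for every $N$ and every order. Truncating the series at the best place leaves an error that is exponentially small in $N$. We also prove that the error is no smaller than that in general, and that the expansion fails when $\beta$ is a large constant times $1/d$.

The behavior of these theories at finite $N$ has been studied by other methods. The cluster expansion of Osterwalder and Seiler~\cite{os} applies when $|\beta|$ is of order $N^{-2}$. Shen, Zhu and Zhu~\cite{szz} used Langevin dynamics to prove exponential decay of correlations and large $N$ factorization for $SU(N)$ when $|\beta|<1/(16(d-1))$; see Nissim~\cite{nissim} for $U(N)$. Cao, Nissim and Sheffield~\cite{cns2} proved the area law for $\beta<1/(8(d-1))$. The rates of decay in these three papers depend on $N$. The string approach gives an area law rate that is uniform in $N$ when $\beta$ is of order $1/N$~\cite{cns1}, and the authors of \cite{cns1} ask for quantitative estimates when $\beta$ is of order one. We obtain rates that are uniform in $N$ throughout the ranges of \cite{szz} and \cite{cns2}.

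The obstacle in the string approach is that the number of ways to merge two loops grows quadratically with their length, so that the loop equation cannot be iterated indefinitely at finite $N$. We iterate it only to compute the first $cN$ Taylor coefficients in $\beta$. The rest of the Taylor series is controlled by a separate argument, which shows that Wilson loop expectations are analytic and bounded in a complex region independent of $N$ and the volume. That argument is a maximum principle for holomorphic functions on a neighborhood of $SU(N)$ in $SL(N,\cc)$.

Sections \ref{string} and \ref{gauge} contain the definitions, and Section \ref{main} contains the results and further references. Sections \ref{prelim} and \ref{loopsec} collect some preliminary lemmas and the loop equation. Analyticity is proved in Sections \ref{maxsec} and \ref{zerosec}, and the expansion in Sections \ref{absconv} and \ref{duality}. The last two sections prove the corollaries and the optimality of the main theorem.

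\section{A string theory on the lattice}\label{string}
We recall the string theory of \cite{jafarov}. Fix $d\ge 2$. Edges of $\zz^d$ are directed, $e^{-1}$ is the reversal of $e$, and $E^+$ is the set of edges pointing in a positive coordinate direction. A loop is a closed path, considered up to cyclic shifts, in which no edge is cyclically followed by its reversal. Erasing such backtracks from a closed path $w$ produces a loop $[w]$, which may be null. The length $|l|$ of a non-null loop is even and at least four. Loops of length four are called plaquettes, so each unit square carries two plaquettes $p$ and $p^{-1}$. For $\Lambda\subseteq\zz^d$, let $E^+_\Lambda$ and $\cp_\Lambda$ be the sets of edges of $E^+$ and of plaquettes whose vertices lie in $\Lambda$. Let $\cp_\Lambda(e)$ be the set of plaquettes in $\cp_\Lambda$ that traverse $e$. It has at most $2(d-1)$ elements. Distances in $\zz^d$ are measured in the $\ell^\infty$ norm.

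A loop sequence is a finite list $s=(l_1,\ldots,l_n)$ of non-null loops, and $|s|:=|l_1|+\cdots+|l_n|$. Null loops are always discarded, and the empty list is denoted by $\emptyset$. A location is an occurrence of an edge in $s$. Let $t(e)$ be the number of occurrences of $e$ minus the number of occurrences of $e^{-1}$, and let
\[
\ell(s):=\sum_{e\in E^+}t(e)^2\le |s|^2\, .
\]
There are five kinds of operations on a sequence $s\ne\emptyset$. Each of the first four involves two occurrences of an undirected edge. Its sign $\sigma$ is $+1$ if they have the same direction, and $-1$ otherwise. Below, $a$ and $b$ denote paths.

\textbf{Splitting:} Take an ordered pair of distinct locations in one loop. Replace $eaeb$ by $([ea],[eb])$, or $eae^{-1}b$ by $([a],[b])$. The weight is $-\sigma/|s|$.

\textbf{Merger:} Take an ordered pair of locations in different loops. Replace $(ea,eb)$ by $[eaeb]$, or $(ea,e^{-1}b)$ by $[ab]$. The weight is $-\sigma/|s|$.

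\textbf{Deformation:} Take a location carrying $e$ and a plaquette $p$ that traverses $e$ or $e^{-1}$. Merge $p$ into the loop at this location. The weight is $-\sigma\beta/(2|s|)$.

\textbf{Expansion:} With the same data, add $p$ to the list as a new loop. The weight is $\sigma\beta/(2|s|)$.

\textbf{Inaction:} Leave $s$ unchanged. The weight is $\ell(s)/|s|$.

Operations with different data are counted separately. Section 2 of \cite{jafarov} also lists mergers that reverse one of the two loops. They do not occur in the loop equation \cite[Theorem 8.1]{jafarov}, and we exclude them.

We write $s_o$ for the result of an operation $o$, and $w_\beta(o)$ for its weight. Its degree $i(o)$ is $1$ for deformations and expansions and $0$ otherwise. Its genus $k(o)$ is $1$ for mergers and inactions and $0$ otherwise. A vanishing trajectory $X$ from $s$ is a finite succession of operations leading from $s$ to $\emptyset$. Its weight $w_\beta(X)$ is the product of the weights of the operations, and its degree and genus are the sums of their degrees and genera.

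For $s$ contained in $\Lambda$, let $\mx^\Lambda_{i,k}(s)$ be the set of vanishing trajectories from $s$ of degree $i$ and genus $k$ that use only plaquettes in $\cp_\Lambda$. Let $\mx^\Lambda_k(s):=\bigcup_i\mx^\Lambda_{i,k}(s)$. Whenever the sums converge absolutely, define
\[
a^\Lambda_{i,k}(s):=\sum_{X\in\mx^\Lambda_{i,k}(s)}w_1(X)\, ,\qquad f^\Lambda_{2k}(s):=\sum_{X\in\mx^\Lambda_k(s)}w_\beta(X)=\sum_{i\ge0}a^\Lambda_{i,k}(s)\beta^i\, .
\]
The superscript is omitted when $\Lambda=\zz^d$.

\section{Gauge theory on a lattice}\label{gauge}
Let $N\ge2$, let $G$ be $SU(N)$ or $U(N)$, and let $\Lambda\subseteq\zz^d$ be finite. A configuration assigns a matrix $Q_e\in G$ to each $e\in E^+_\Lambda$, and $Q_{e^{-1}}:=Q_e^{-1}$. For a path $w$, let $Q_w$ be the ordered product of the matrices along $w$. Write $\tr:=N^{-1}\Tr$, and for $s=(l_1,\ldots,l_n)$ put
\[
W_l:=\Tr Q_l\, ,\qquad \widehat W_s:=\prod_{j=1}^n\tr Q_{l_j}\, ,\qquad S:=\frac N2\sum_{p\in\cp_\Lambda}W_p\, .
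\]
Thus $S$ is $N$ times the sum of $\Re W_p$ over unit squares, as in \cite{jafarov, szz}. With $dQ$ denoting the product Haar measure, define
\[
Z_{N,\Lambda}(\beta):=\int e^{\beta S}\,dQ\, ,\qquad \smallavg{F}:=\frac{1}{Z_{N,\Lambda}(\beta)}\int Fe^{\beta S}\,dQ\, ,\qquad \phi_{N,\Lambda}(s):=\smallavg{\widehat W_s}\, .
\]
These definitions also make sense for complex $\beta$, provided that $Z_{N,\Lambda}(\beta)\ne0$.

The proofs use conditioned versions of this theory. Fix a set $A\subseteq E^+_\Lambda$, whose elements are called free edges, and matrices $\Omega_e\in U(N)$ for $e\in E^+_\Lambda$. For $g\in\Gamma:=SU(N)^A$, put $Q_e=g_e\Omega_e$ if $e\in A$, and $Q_e=\Omega_e$ otherwise. Define $Z^{A,\Omega}(\beta)$ and $\phi^{A,\Omega}(s)$ as above, integrating over $g\in\Gamma$. Let $n(s)$ be the number of locations in $s$ that carry a free edge or its reversal, and let $\nu>0$ be any number such that
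\begin{equation}\label{nudef}
\sum_{p\in\cp_\Lambda(e)}n(p)\le\nu\quad\text{for all }e\in A\, .
\end{equation}
A Haar distributed element of $U(N)$ is a Haar distributed element of $SU(N)$ times an independent uniform phase. So for real $\beta$, either group, and any $A$, the number $\phi_{N,\Lambda}(s)$ is an average of $\phi^{A,\Omega}(s)$ with respect to a probability measure on $\Omega$. This reduction of $U(N)$ to $SU(N)$ is taken from \cite{cns2, nissim}.

The edges parallel to the last axis form a forest. Setting their matrices equal to $I$ does not change the Haar integral of a gauge invariant function. We call this the \emph{axial gauge}. Here $A$ consists of the remaining edges, and $\Omega_e=I$ for $e\notin A$. For $e\in A$, the matrix $\Omega_e$ is $I$ if $G=SU(N)$ and is a phase if $G=U(N)$. A free edge lies in at most $2(d-2)$ squares with four free edges and at most two squares with two free edges. So in the axial gauge we may take $\nu=8d-12$.

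\section{Results}\label{main}
Let
\[
\beta_0(2):=\frac1{12}\, ,\qquad \beta_0(d):=\frac1{16d-24}\quad\text{for }d\ge3\, .
\]
Note that $1/(16(d-1))<\beta_0(d)\le1/(12(d-1))$ for all $d\ge 2$. The main result is the following.

\begin{thm}\label{maintheorem}
Let $G$ be $SU(N)$ or $U(N)$, and let $0<\tau<1$. There is a constant $C$, depending only on $\tau$, such that the following statements hold for all $d\ge2$, all real $\beta$ with $|\beta|\le\tau\beta_0(d)$, all loop sequences $s\ne\emptyset$ and all $k\ge0$. Write $M_k(s):=2^{|s|}C^{2k+1}(2k)!$.
\begin{itemize}
\item[(i)] The sum over trajectories of genus $k$ converges absolutely, and
\[
\sum_{X\in\mx_k(s)}|w_\beta(X)|\le M_k(s)\, .
\]
\item[(ii)] For every $N\ge2$ and every finite $\Lambda$ containing $s$,
\[
\biggl|\phi_{N,\Lambda}(s)-\sum_{j=0}^{k-1}\frac{f^\Lambda_{2j}(s)}{N^{2j}}\biggr|\le\frac{M_k(s)}{N^{2k}}\, .
\]
\item[(iii)] If $\Lambda$ contains all vertices within distance $R$ of $s$, then
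\[
|f^\Lambda_{2k}(s)-f_{2k}(s)|\le M_k(s)e^{-R/C}\, .
\]
\end{itemize}
\end{thm}

Choosing $k=\lfloor N/(2eC)\rfloor$ makes the error in (ii) at most $C'2^{|s|}e^{-N/C'}$, where $C'$ depends only on $\tau$. The coefficients are the same for the two groups, so their Wilson loop expectations agree up to such an error. By (iii), every infinite volume limit point satisfies (ii) with the coefficients $f_{2j}(s)$. Also, if the distance from $s$ to the complement of $\Lambda_N$ grows faster than $\log N$, then for every $k$,
\begin{equation}\label{limitform}
\lim_{N\to\infty}N^{2k}\biggl(\phi_{N,\Lambda_N}(s)-\sum_{j=0}^{k}\frac{f_{2j}(s)}{N^{2j}}\biggr)=0\, .
\end{equation}
This is the form of the expansion in \cite[Theorem 4.1]{jafarov}. It is stated there for arbitrary increasing sets $\Lambda_N$ with union $\zz^d$, but Theorem \ref{optimal}(c) below shows that some condition on their growth is needed.

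For unitary matrix models with a fixed number of matrices, the large $N$ limit and the expansion to all orders are due to Collins, Guionnet and Maurel-Segala~\cite{cgm} and Guionnet and Novak~\cite{gn}. Lemoine~\cite{lemoine} has recently proved an expansion to all orders on $\zz^d$, with an unspecified threshold independent of the order, for $U(N)$ with the heat kernel action in place of the Wilson action. That result does not include a representation by surface sums or a bound on the growth of the remainder with the order. Surface sums for the Wilson action are developed in \cite{cps, bcs}.

The main new ingredient of the proof is the next theorem.

\begin{thm}\label{zerofree}
Let $G=SU(N)$. For every $0<\tau<1$ there is $\eta>0$, depending only on $\tau$, with the following property. Suppose that $\beta\in\cc$ satisfies either
\[
|\beta|\le\frac1{50(d-1)}\, ,\qquad\text{or}\qquad |\Re\beta|\le\tau\beta_0(d)\ \text{ and }\ |\Im\beta|\le\frac{\eta}{d-1}\, .
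\]
Then $Z_{N,\Lambda}(\beta)\ne0$ and $|\phi_{N,\Lambda}(s)|\le(3/2)^{|s|}$ for all $N\ge2$, all finite $\Lambda$ and all $s$ in $\Lambda$.
\end{thm}

The proof is motivated by the complex Langevin method of Parisi~\cite{parisi} and Klauder~\cite{klauder}. It is well known that this method requires the complexified process to stay near the unitary group, and in simulations this is encouraged by gauge cooling~\cite{sss}. We use instead the freedom to write the Laplacian of a holomorphic function in different ways. One of them exhibits a restoring force, which is a complex counterpart of the positive Ricci curvature used in \cite{szz}. For complex couplings in two special unitary integrals, see Novak~\cite{novak}.

The first corollary is the area law in the range of \cite{cns2}, with constants that do not depend on $N$.

\begin{cor}\label{arealaw}
Let $G$ be $SU(N)$ or $U(N)$, and let $0<\tau<1$. There is $C$, depending only on $\tau$, such that for real $|\beta|\le\tau/(8(d-1))$, all $N\ge2$, all finite $\Lambda$ and all rectangular loops $l$ in $\Lambda$,
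\[
|\phi_{N,\Lambda}(l)|\le Ce^{-\area(l)/C}\, .
\]
\end{cor}

The second corollary concerns correlations. Note that the traces in it are not normalized.

\begin{cor}\label{massgap}
Let $G=SU(N)$ and $0<\tau<1$. There is $C$, depending only on $\tau$, such that for real $|\beta|\le\tau\beta_0(d)$, all $N\ge2$, all finite $\Lambda$ and all loops $l,l'$ in $\Lambda$ at distance $R$ from each other,
\[
|\smallavg{W_lW_{l'}}-\smallavg{W_l}\smallavg{W_{l'}}|\le C\,2^{|l|+|l'|}e^{-R/C}\, .
\]
\end{cor}

The last result shows that Theorem \ref{maintheorem} is sharp in three respects. An exhaustion is an increasing sequence of finite sets with union $\zz^d$.

\begin{thm}\label{optimal}
Let $G=SU(N)$ and let $p$ be a plaquette.
\begin{itemize}
\item[(a)] For every $d\ge2$ and $0<\beta_1<\beta_0(d)$ there is $c>0$ such that for all odd $N\ge3$, all finite $\Lambda$ containing $p$ and all $k$,
\[
\sup_{-\beta_1\le\beta\le\beta_1}\biggl|\phi_{N,\Lambda}(p)-\sum_{j=0}^{k-1}\frac{f^\Lambda_{2j}(p)}{N^{2j}}\biggr|\ge e^{-cN}\, .
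\]
\item[(b)] There is $d_0$ such that for $d\ge d_0$ and $\beta=40/(d-1)$,
\[
\sum_{i\ge0}|a_{i,0}(p)|\beta^i\le\frac14\, ,
\]
while there are arbitrarily fast growing exhaustions with $\phi_{N,\Lambda_N}(p)\ge1/2$ for all $N$. Moreover, for every $d\ge2$ and $|\beta|\ge2$, the sum over $\mx_0(p)$ does not converge absolutely.
\item[(c)] Let $d\ge3$. For all but countably many real $\beta$ with $|\beta|<\beta_0(d)$, there is an exhaustion along which $N^2(\phi_{N,\Lambda_N}(p)-f_0(p))$ is unbounded.
\end{itemize}
\end{thm}

By (a), the factor $C^{2k+1}$ in Theorem \ref{maintheorem}(ii) cannot be replaced by $\epsilon_k^{2k}$ with $\epsilon_k\to0$, as one sees by taking $k$ to be a large multiple of $N$. By (b), the best possible threshold in Theorem \ref{maintheorem} lies between two absolute multiples of $1/d$. In high dimensions, the planar series still converges at $\beta=40/(d-1)$ but gives the wrong answer. This agrees with the picture of Drouffe, Parisi and Sourlas~\cite{dps}. We do not determine the exact threshold in any dimension. For $d=2$, the large $N$ transition found by Gross and Witten~\cite{gw} is at $\beta=1$.

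\section{Preliminary lemmas}\label{prelim}
\begin{lmm}\label{schwarz}
Let $\mr\subseteq\cc$ be an open rectangle containing $0$, and let $\mr'\subseteq\mr$ be compact. There is $\theta\in[1/2,1)$, unchanged when both sets are dilated, such that $\sup_{\mr'}|h|\le\theta^n\sup_\mr|h|$ for every holomorphic $h$ on $\mr$ that vanishes to order at least $n$ at $0$.
\end{lmm}
\begin{proof}
Map $\mr$ conformally onto the unit disc, fixing $0$, and apply the Schwarz lemma.
\end{proof}

\begin{lmm}\label{parity}
If $s$ is a list of plaquettes with $t(e)=0$ for all $e$, then the number of plaquettes in $s$ is even.
\end{lmm}
\begin{proof}
Give the undirected edge from $x$ in the positive direction $\mu$ the label $x_1+\cdots+x_{\mu-1}$ modulo $2$. The labels around any plaquette add up to $1$. Each undirected edge occurs in $s$ an even number of times, so the total is $0$.
\end{proof}

For an $N\times N$ matrix $M$, let $\|M\|$ be its operator norm, and put
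\[
\|M\|_2:=(\tr M^*M)^{1/2}\, ,\qquad M^0:=M-(\tr M)I\, ,\qquad M^{\mathrm h}:=(M+M^*)/2\, .
\]
Given $\lambda\ge0$, define the unitarily invariant norm
\[
\Phi(M):=\|M\|+\lambda\|M\|_2\, .
\]
If $g=Ue^Y$ with $U$ unitary and $Y$ Hermitian, let $|g|_\Phi:=\Phi(Y)$. This quantity depends only on the singular values of $g$.

\begin{lmm}\label{normlemma}
For invertible $g,h$ we have $|g^{-1}|_\Phi=|g|_\Phi$ and $|gh|_\Phi\le|g|_\Phi+|h|_\Phi$. For any $M$ we have $\Phi(M^0)\le\frac{2+\lambda}{1+\lambda}\Phi(M)$.
\end{lmm}
\begin{proof}
The first claim is clear. Let $y(g)$ be the decreasingly ordered vector of logarithms of the singular values of $g$. Then $y(gh)$ is majorized by $y(g)+y(h)$ \cite[Section III.4]{bhatia}, and so it is a convex combination of permutations of that vector. This gives the second claim. For the third, note that $\|M^0\|_2\le\|M\|_2$ and $|\tr M|\le\|M\|_2\le\Phi(M)/(1+\lambda)$.
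\end{proof}

We will also use two standard facts. First, multiplying $g_e$ by $e^{2\pi i/N}$ shows that $\int_\Gamma\widehat W_s\,dg=0$ unless $N$ divides $t(e)$ for every free edge $e$. Second, for $m=1$ or $2$, the coefficient of $\beta^i$ in the joint cumulant of $W_{l_1},\ldots,W_{l_m}$ under $\smallavg{\cdot}$ is
\begin{equation}\label{cumulant}
\frac{(N/2)^i}{i!}\sum_{p_1,\ldots,p_i\in\cp_\Lambda}\kappa(W_{l_1},\ldots,W_{l_m},W_{p_1},\ldots,W_{p_i})\, ,
\end{equation}
where $\kappa$ is the joint cumulant under the Haar measure. It vanishes if its arguments can be divided into two nonempty independent groups.

\section{The master loop equation for finite $N$}\label{loopsec}
Let $(X_a)$ be a basis of $\mathfrak{su}(N)$ with $\Tr(X_aX_b)=-\delta_{ab}$. Then $\sum_aX_a\otimes X_a$ is $N^{-1}I\otimes I$ minus the flip operator. Equivalently,
\begin{equation}\label{magic}
\sum_aX_aMX_a=\frac MN-(\Tr M)I\, ,\qquad \sum_a\Tr(X_aM)X_a=-M^0\, .
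\end{equation}
Consider a conditioned theory. The functions $S$ and $\widehat W_s$ extend holomorphically to $\Gamma_\cc:=SL(N,\cc)^A$, because they are polynomials in the entries of $g_e$ and $g_e^{-1}$. For a traceless matrix $X$, let $\partial_{e,X}$ be the derivative at $t=0$ along $g_e\mapsto e^{tX}g_e$. On holomorphic functions it is complex linear in $X$. Write $\partial_{e,a}:=\partial_{e,X_a}$, and put
\[
\Delta:=\sum_{e\in A}\sum_a\partial_{e,a}^2\, ,\qquad D:=\sum_{e\in A}\sum_a(\partial_{e,a}S)\partial_{e,a}\, ,\qquad \ml:=\frac1N(\Delta+\beta D)\, .
\]
Integration by parts gives, for every smooth $u$ and every complex $\beta$,
\begin{equation}\label{ibp}
\int_\Gamma(\ml u)e^{\beta S}\,dg=0\, .
\end{equation}
Write each $p\in\cp_\Lambda(e)$ so that it begins with $e$. Then $\partial_{e,X}S$ is the sum over these $p$ of $\frac N2\Tr(X(Q_p-Q_p^{-1}))$. So by \eqref{magic},
\begin{equation}\label{drift}
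\frac\beta ND=\sum_{e\in A}\partial_{e,B_e}\, ,\qquad\text{where}\quad B_e:=-\frac\beta2\sum_{p\in\cp_\Lambda(e)}(Q_p-Q_p^{-1})^0\, .
\end{equation}

The following is Jafarov's form \cite[Theorem 4.2]{jafarov} of the Makeenko--Migdal equation~\cite{mm}. We need it up to the boundary of $\Lambda$, so we include the short proof, which follows the approach of \cite{ssz}.

\begin{lmm}\label{loopeq}
Let $G=SU(N)$, let $s\ne\emptyset$ lie in $\Lambda$, and suppose that $Z_{N,\Lambda}(\beta)\ne0$. Then
\[
\phi_{N,\Lambda}(s)=\sum_ow_\beta(o)N^{-2k(o)}\phi_{N,\Lambda}(s_o)\, ,
\]
where $o$ ranges over the operations on $s$ that use no plaquette outside $\cp_\Lambda$.
\end{lmm}
\begin{proof}
Take $A=E^+_\Lambda$ and $\Omega_e=I$. The derivative $\partial_{e,a}$ inserts $X_a$ before an occurrence of $Q_e$, or $-X_a$ after an occurrence of $Q_e^{-1}$. Thus $N^{-1}\Delta\widehat W_s$ is a sum over ordered pairs of locations carrying the same undirected edge, each with its sign $\sigma$. Evaluate the sum over $a$ by \eqref{magic}. The term $N^{-1}I\otimes I$ contributes $N^{-2}\ell(s)\widehat W_s$ in total. The flip contributes $-\widehat W_s$ when the two locations coincide, $-\sigma\widehat W_{s_o}$ for a splitting $o$, and $-\sigma N^{-2}\widehat W_{s_o}$ for a merger $o$. Similarly, $N^{-1}\beta D\widehat W_s$ is a sum over a location and a plaquette. There the flip gives the deformation with coefficient $-\sigma\beta/2$, and the other term gives the expansion with coefficient $\sigma\beta/2$. Hence
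\[
\ml\widehat W_s=|s|\biggl(-\widehat W_s+\sum_ow_\beta(o)N^{-2k(o)}\widehat W_{s_o}\biggr)\, ,
\]
and the claim follows from \eqref{ibp}.
\end{proof}

\section{A maximum principle on the complexified group}\label{maxsec}
The first two lemmas concern a single matrix, so we drop the subscript $e$. Any $g\in SL(N,\cc)$ can be written as $g=Ue^YV$, where $U,V\in SU(N)$ and $Y=\operatorname{diag}(y_1,\ldots,y_N)$ is real and traceless. Let $H=H(Y)$ be the traceless diagonal matrix with entries
\[
H_j:=\frac1N\sum_{k=1}^N\tanh\frac{y_j-y_k}2\, .
\]

\begin{lmm}\label{radial}
There are smooth curves $\gamma_a$ in $SU(N)\,g\,SU(N)$, with $\gamma_a(0)=g$, such that for every $u$ holomorphic near $g$,
\[
\frac1N\Delta u(g)=\frac1N\sum_a(u\circ\gamma_a)''(0)+\frac d{dt}\Big|_{t=0}u(Ue^{Y-tH}V)\, .
\]
\end{lmm}
\begin{proof}
Let $f(h):=u(Ue^{Y/2}he^{Y/2}V)$. The map $X\mapsto\partial_X^2u(g)$ is a complex quadratic form. The tensor $\sum_aX_a\otimes X_a$ does not depend on the basis and is invariant under conjugation by $SL(N,\cc)$. Therefore $\Delta u(g)=\Delta f(I)$.

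Use a basis that consists of diagonal matrices and the matrices
\[
X=(\xi E_{jk}-\bar\xi E_{kj})/\sqrt2\, ,\qquad j<k\, ,\quad\xi\in\{1,\sqrt{-1}\}\, ,
\]
where $E_{jk}$ are the matrix units. For such an $X$ put $\delta:=(y_j-y_k)/2$, and for diagonal $X$ put $\delta:=0$. Let $J:=X/(2\cosh\delta)\in\mathfrak{su}(N)$ and
\[
\gamma(t):=Ue^{tJ}e^Ye^{tJ}V\, .
\]
Then $u(\gamma(t))=f(e^{tJ_-}e^{tJ_+})$, where $J_\pm:=e^{\pm Y/2}Je^{\mp Y/2}$. In the diagonal case $J_\pm=X/2$. In the other case,
\[
J_\pm=\frac{\xi e^{\pm\delta}E_{jk}-\bar\xi e^{\mp\delta}E_{kj}}{2\sqrt2\cosh\delta}\, ,\qquad [J_-,J_+]=\frac{\tanh\delta}2\,(E_{jj}-E_{kk})\, .
\]
In both cases $J_-+J_+=X$, and so
\[
e^{tJ_-}e^{tJ_+}=\exp\Bigl(tX+\frac{t^2}2[J_-,J_+]+O(t^3)\Bigr)\, .
\]
Hence $(u\circ\gamma)''(0)=\partial_X^2f(I)+\partial_{[J_-,J_+]}f(I)$. The commutators add up to $NH$ over the basis. Finally, $f(e^{-tH})=u(Ue^{Y-tH}V)$.
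\end{proof}

\begin{lmm}\label{restoring}
Suppose that $\Phi(Y)\le r$, where $r>0$. Then for all small $t\ge0$,
\[
\Phi(Y-tH)\le r-\frac t2\tanh r\, .
\]
\end{lmm}
\begin{proof}
Let $c:=\tanh(r)/(2r)$. Since $|y_j-y_k|\le2r$, we can write
\[
\tanh\frac{y_j-y_k}2=(c+c_{jk})(y_j-y_k)\, ,\qquad c_{jk}=c_{kj}\ge0\, .
\]
Since $\sum_ky_k=0$, this gives
\[
y_j-tH_j=(1-tc)y_j-\frac tN\sum_kc_{jk}(y_j-y_k)\, .
\]
For small $t$, the right side is $1-tc$ times the image of $(y_j)$ under a doubly stochastic matrix. Such a matrix is a convex combination of permutations, so $\Phi(Y-tH)\le(1-tc)\Phi(Y)$.
\end{proof}

Now return to a conditioned theory. For $\lambda\ge0$ and $0<r\le0.3$, define the compact set
\[
K:=\{g\in\Gamma_\cc:\ |g_e|_\Phi\le r\text{ for all }e\in A\}\, .
\]
On $K$ we have $\|g_e^{\pm1}\|\le e^{0.3}<3/2$, and therefore
\begin{equation}\label{Wbound}
\max_K|\widehat W_s|\le(3/2)^{n(s)}\, .
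\end{equation}
Call $\beta\in\cc$ admissible for $K$ if
\[
\Phi(B_e^{\mathrm h})<\tfrac12\tanh r\quad\text{on $K$, for all }e\in A\, .
\]
By compactness, the admissible $\beta$ form an open set.

\begin{lmm}\label{maxprinciple}
Let $\beta$ be admissible, and let $u$ be holomorphic near $K$. If the maximum of $\Re u$ over $K$ is attained at $g$, then $\Re\ml u(g)\le0$.
\end{lmm}
\begin{proof}
Write $g_e=U_ee^{Y_e}V_e$ as above, and define $g(t)\in\Gamma_\cc$ by
\[
g_e(t):=e^{tB_e}U_ee^{Y_e-tH(Y_e)}V_e\, ,
\]
with $B_e$ evaluated at $g$. By Lemma \ref{radial} and \eqref{drift},
\[
\ml u(g)=\frac1N\sum_{e,a}(u\circ\gamma_{e,a})''(0)+\frac d{dt}\Big|_{t=0}u(g(t))\, ,
\]
where $\gamma_{e,a}$ moves only the coordinate $g_e$ and preserves its singular values. These curves lie in $K$, so the first term has nonpositive real part. Next, $|e^{tB_e}|_\Phi=t\Phi(B_e^{\mathrm h})+O(t^2)$ as $t\downarrow0$. By Lemmas \ref{normlemma} and \ref{restoring},
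\[
|g_e(t)|_\Phi\le r+t\bigl(\Phi(B_e^{\mathrm h})-\tfrac12\tanh r\bigr)+O(t^2)\, .
\]
So $g(t)\in K$ for small $t\ge0$, and the second term also has nonpositive real part.
\end{proof}

\begin{lmm}\label{admissible}
For $0<\tau<1$ there is $\eta>0$, depending only on $\tau$, such that $\beta$ is admissible for some $K$ whenever
\begin{equation}\label{region}
|\beta|\le\frac1{50(d-1)}\, ,\qquad\text{or}\qquad|\Re\beta|\le\frac\tau{2\nu}\ \text{ and }\ |\Im\beta|\le\frac\eta{d-1}\, .
\end{equation}
\end{lmm}
\begin{proof}
On $K$, Lemma \ref{normlemma} gives $Q_p=U_pe^{Y_p}$, with $U_p$ unitary, $Y_p$ Hermitian and $\Phi(Y_p)\le n(p)r\le4r$. The adjoint of $\beta Q_p^{-1}$ is $\bar\beta U_pe^{-Y_p}$. So $\frac\beta2(Q_p-Q_p^{-1})$ has the same Hermitian part as $U_pM_p$, where
\[
M_p:=\tfrac12(\beta e^{Y_p}-\bar\beta e^{-Y_p})=\Re\beta\,\sinh Y_p+\sqrt{-1}\,\Im\beta\,\cosh Y_p\, .
\]
By \eqref{drift} and Lemma \ref{normlemma},
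\[
\Phi(B_e^{\mathrm h})\le\frac{2+\lambda}{1+\lambda}\sum_{p\in\cp_\Lambda(e)}\Phi(M_p)\, .
\]
In the first case of \eqref{region}, take $\lambda=0$ and $r=0.3$. The right side is at most
\[
4(d-1)|\beta|\cosh1.2<0.145<\tfrac12\tanh0.3\, .
\]
In the second case, use $\Phi(\sinh Y_p)\le\frac14n(p)\sinh4r$ and $\Phi(\cosh Y_p)\le(1+\lambda)\cosh4r$. With \eqref{nudef}, these give
\[
\Phi(B_e^{\mathrm h})\le\frac{2+\lambda}{1+\lambda}\cdot\frac{\tau\sinh4r}8+2(2+\lambda)\eta\cosh4r\, .
\]
This is less than $\frac12\tanh r$ if we take $\lambda$ large, then $r$ small, and then $\eta$ small, depending only on $\tau$.
\end{proof}

\section{Absence of zeros}\label{zerosec}
To apply the maximum principle, we need holomorphic solutions of the Poisson equation for $\ml$. No uniformity in $N$ or $\Lambda$ is required at this step. A polynomial will mean a polynomial in the entries of the matrices $g_e$ and $g_e^{-1}$. Let
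\[
\mathcal T:=\{g\in\Gamma_\cc:\ \|g_e^{\pm1}\|<2\text{ for all }e\in A\}\, .
\]
This is a connected open set containing $K$.

\begin{lmm}\label{poisson}
For all $\beta$ outside a countable set, and every polynomial $F$, there are a constant $c$ and a holomorphic function $u$ on $\mathcal T$ such that $\ml u=F-c$.
\end{lmm}
\begin{proof}
Let $\mv_n\subseteq L^2(\Gamma)$ be the space of polynomials of degree at most $n$, and let $\mw_n:=\mv_n\ominus\mv_{n-1}$ for $n\ge1$. These spaces are invariant under translations, and hence under $\partial_{e,a}$ and $\Delta$. The dimension of $\mv_n$ grows at most polynomially in $n$.

If $v\in\mv_n$, then
\begin{equation}\label{growth}
\sup_{\mathcal T}|v|\le2^n\sup_\Gamma|v|\le2^n(\dim\mv_n)^{1/2}\|v\|_{L^2}\, .
\end{equation}
For the first inequality, write $g_e=U_ee^{Y_e}$ with $Y_e$ Hermitian and $\|Y_e\|<\log2$. The function $z\mapsto v((U_ee^{zY_e})_e)$ is a finite sum of exponentials with real exponents of modulus at most $n\log2$. It is bounded by $\sup_\Gamma|v|$ on the imaginary axis, so the Phragm\'en--Lindel\"of principle gives the claim at $z=1$. The second inequality holds because the squared moduli of an orthonormal basis of $\mv_n$ have a constant sum, by translation invariance.

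Let $\mathcal H$ be the Hilbert space of sums $\sum_{n\ge1}v_n$ with $v_n\in\mw_n$ and $\sum_n9^n\|v_n\|_{L^2}^2<\infty$. By \eqref{growth}, its elements extend holomorphically to $\mathcal T$. Let $\lambda_n>0$ be the smallest eigenvalue of $-\Delta$ on $\mw_n$. The spaces $\mw_n$ are orthogonal, and $\Delta$ has discrete spectrum with finite multiplicities, so $\lambda_n\to\infty$.

Let $\Pi$ be the projection onto functions of mean zero, and let $T:=\Pi D\Delta^{-1}$. The coefficients $\partial_{e,a}S$ of $D$ lie in $\mv_4$, and so do their complex conjugates on $\Gamma$. Hence $T$ maps $\mw_n$ into the sum of the $\mw_m$ with $|m-n|\le4$. Since $D$ has order one, the $L^2$ norm of $T$ on $\mw_n$ is $O(\lambda_n^{-1/2})$. It follows that $T$ is compact on $\mathcal H$, and $1+\beta T$ is invertible for all $\beta$ outside a countable set.

For such $\beta$, let $u:=N\Delta^{-1}(1+\beta T)^{-1}\Pi F\in\mathcal H$. Then $\Pi\ml u=\Pi F$, so $\ml u-F$ is constant on $\Gamma$. Since $\Gamma$ is a real form of $\Gamma_\cc$, the identity theorem shows that it is constant on $\mathcal T$.
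\end{proof}

\begin{thm}\label{conditioned}
In any conditioned theory, if $\beta$ satisfies \eqref{region}, then $Z^{A,\Omega}(\beta)\ne0$ and $|\phi^{A,\Omega}(s)|\le(3/2)^{n(s)}$ for every $s$ in $\Lambda$.
\end{thm}
\begin{proof}
Fix $K$. We claim that for every admissible $\beta$ and every polynomial $F$,
\begin{equation}\label{keybound}
\biggl|\int_\Gamma Fe^{\beta S}\,dg\biggr|\le|Z^{A,\Omega}(\beta)|\max_K|F|\, .
\end{equation}
Both sides are continuous in $\beta$, and admissibility is an open condition. So we may assume that Lemma \ref{poisson} applies, and write $\ml u=F-c$. By \eqref{ibp}, the integral equals $cZ^{A,\Omega}(\beta)$. Choose $\zeta$ with $|\zeta|=1$ and $\zeta c=|c|$. By Lemma \ref{maxprinciple} applied to $-\zeta u$, there is $g\in K$ with $\Re(\zeta F(g))-|c|\ge0$. This proves \eqref{keybound}.

If $Z^{A,\Omega}(\beta)=0$, then by \eqref{keybound} the nonzero continuous function $e^{\beta S}$ integrates to zero against every polynomial. This contradicts the Stone--Weierstrass theorem. The result now follows from \eqref{keybound}, \eqref{Wbound} and Lemma \ref{admissible}.
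\end{proof}

\begin{proof}[Proof of Theorem \ref{zerofree}]
Apply Theorem \ref{conditioned} in the axial gauge, where $1/(2\nu)=1/(16d-24)\ge\beta_0(d)$.
\end{proof}

\section{Absolute convergence of the sum over trajectories}\label{absconv}
As in \cite{chatterjee, cj, jafarov}, we bound sums over trajectories using a weight that is multiplicative over loops. Those papers use Catalan numbers. Our weight depends on an upper bound $q$ for the total length, and its correction term $\delta$ limits the cost of a merger to $O(q)$. This is what produces the exponent $2k$ in \eqref{bbound}.

Fix an integer $q\ge4$. Put $\rho:=1/(12(d-1))$ and $\delta:=1/(9q)$, and for $m\ge2$ let
\[
v(m):=\frac1{m^2}+\delta\, ,\qquad\omega(m):=\frac1{16}\Bigl(\frac94\Bigr)^mv(m)\, .
\]
For $s=(l_1,\ldots,l_n)$ and $i\ge0$, let
\[
\Psi(s,i):=\rho^{-i}\prod_{j=1}^n\omega(|l_j|/2)\le\rho^{-i}(3/2)^{|s|}\, ,
\]
and let $\Psi(s,-1):=0$. Call $(s,i)$ a state if $i\ge0$ and $|s|+4i\le q$. If $(s,i)$ is a state and $i(o)\le i$, then $(s_o,i-i(o))$ is also a state.

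\begin{lmm}\label{contraction}
If $(s,i)$ is a state with $s\ne\emptyset$, and $0\le\epsilon\le(60q)^{-2}$, then
\[
\sum_o|w_1(o)|\,\epsilon^{k(o)}\,\Psi(s_o,i-i(o))\le0.99\,\Psi(s,i)\, .
\]
\end{lmm}
\begin{proof}
Since $\frac49v(m)\le v(m+1)\le v(m)$ and $\delta\le1/36$, we have
\[
\omega(m)\le\omega(m+1)\le\tfrac94\omega(m)\, ,\qquad0.079<\omega(2)<0.088\, ,\qquad v(3)\le\tfrac12v(2)\, .
\]
Also, $\sum_{j\ge2}j^{-2}<0.645$ and $\frac1{j^2(m-j)^2}\le\frac2{m^2}\bigl(\frac1{j^2}+\frac1{(m-j)^2}\bigr)$. So for $m\le q$,
\begin{equation}\label{convolution}
\sum_{j=2}^{m-2}v(j)v(m-j)\le\frac{2.58}{m^2}+1.29\,\delta+m\delta^2\le2.58\,v(m)\, .
\end{equation}
Fix a location $x$ in a loop of length $2m$. We bound the contribution of the operations whose first location is $x$, in units of $\Psi(s,i)/|s|$.

\emph{Splittings.} The two closed paths produced by a splitting are nonempty and can backtrack only at their base points. So their cores are non-null. The lengths of the two paths are $(2j,2m-2j)$ if $\sigma=1$, and $(2j,2m-2j-2)$ if $\sigma=-1$. For each sign, the second location is determined by $j$. By the monotonicity of $\omega$ and \eqref{convolution}, the contribution is at most $2\cdot2.58/16=0.3225$. There are no splittings if $m=2$.

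\emph{Deformations.} There are at most $2(d-1)$ of each sign. They produce loops of length at most $2m+2$ if $\sigma=-1$, and $2m+4$ if $\sigma=1$. So those with a non-null result contribute at most
\[
\frac{\omega(m+1)+\omega(m+2)}{12\,\omega(m)}\le\frac1{12}\Bigl(\frac94+\frac{81}{16}\Bigr)<0.61\, ,
\]
and at most half of this if $m=2$. The result is null only when $m=2$ and the plaquette is the reversal of the loop. This case contributes $\rho/(2\omega(2))<0.53$.

\emph{Expansions.} There are at most $4(d-1)$, and they contribute at most $\omega(2)/6<0.015$.

These three kinds of operations therefore contribute less than $0.948$ in total, whether $m=2$ or $m\ge3$.

\emph{Mergers.} There are at most $q$. A merger with a loop of length $2m'$ multiplies $\Psi$ by at most
\[
\frac{\max\{\omega(m+m'),1\}}{\omega(m)\omega(m')}\le\max\Bigl\{\frac{16}\delta,\frac1{\omega(2)^2}\Bigr\}=144q\, .
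\]
So mergers contribute at most $144q^2\epsilon$.

Now sum over the $|s|$ locations, and add the inaction, which contributes at most $q\epsilon\Psi(s,i)$. The total is at most $(0.948+145/3600)\Psi(s,i)<0.99\,\Psi(s,i)$.
\end{proof}

Let $b_{i,k}(s)$ be the sum of $|w_1(X)|$ over $X\in\mx_{i,k}(s)$. Then $|a^\Lambda_{i,k}(s)|\le b_{i,k}(s)$ for every $\Lambda$.

\begin{lmm}\label{coefficients}
Let $s\ne\emptyset$, $i\ge0$ and $q_i:=|s|+4i$. Then
\begin{equation}\label{bbound}
\sum_{k\ge0}b_{i,k}(s)(60q_i)^{-2k}\le(3/2)^{|s|}(12(d-1))^i\, .
\end{equation}
If $G=SU(N)$, $\Lambda$ is a finite set containing $s$, and $N\ge60q_i$, then the coefficient of $\beta^i$ in the Taylor series of $\phi_{N,\Lambda}(s)$ is $\sum_ka^\Lambda_{i,k}(s)N^{-2k}$. Moreover, $f_0^\Lambda(s,s')=f_0^\Lambda(s)f_0^\Lambda(s')$ as power series in $\beta$, where $(s,s')$ denotes concatenation.
\end{lmm}
\begin{proof}
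Take $q=q_i$ and $\epsilon=(60q)^{-2}$. For a state $(s',i')$, sum $|w_1(X)|\epsilon^{\operatorname{genus}(X)}$ over the vanishing trajectories from $s'$ of degree $i'$ with at most $n$ steps. By Lemma \ref{contraction} and induction on $n$, the sum is at most $\Psi(s',i')$. Letting $n\to\infty$ gives \eqref{bbound}.

Now let $\epsilon=N^{-2}\le(60q)^{-2}$. On the finite set of states in $\Lambda$, consider the linear system
\begin{equation}\label{system}
h(s',i')=\sum_ow_1(o)\,\epsilon^{k(o)}\,h(s'_o,i'-i(o))\qquad(s'\ne\emptyset)\, ,
\end{equation}
where only plaquettes in $\Lambda$ are used, $h(\emptyset,i')=1_{\{i'=0\}}$ and $h(\cdot,-1)=0$. The Taylor coefficients of $\phi_{N,\Lambda}$ solve this system by Lemma \ref{loopeq}. The absolutely convergent sums $\sum_ka^\Lambda_{i',k}(s')\epsilon^k$ solve it by decomposition according to the first step. By Lemma \ref{contraction}, the difference $h$ of two solutions satisfies $\max|h/\Psi|\le0.99\max|h/\Psi|$. So the two solutions coincide.

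For the last claim, take $\epsilon=0$ and $q$ arbitrarily large. Every operation that remains in \eqref{system} acts on just one part of a pair $(s,s')$, so the system makes sense for functions of such pairs. The coefficients of $f_0^\Lambda(s,s')$ solve it. So do those of $f_0^\Lambda(s)f_0^\Lambda(s')$, as one sees by multiplying the equations for $s$ and $s'$ by $|s|f_0^\Lambda(s')$ and $|s'|f_0^\Lambda(s)$ and adding them. The same uniqueness argument applies.
\end{proof}

\begin{proof}[Proof of parts \textup{(i)} and \textup{(iii)} of Theorem \ref{maintheorem}]
Choose $0<\alpha\le1/4$ with $\tau e^{4\alpha}<1$. Since $x^{2k}\le(2k)!\,\alpha^{-2k}e^{\alpha x}$ for $x\ge0$, and $\frac32e^{1/4}<2$, we have for all integers $n\ge0$,
\begin{equation}\label{gevrey}
(3/2)^{|s|}\sum_{i\ge n}\tau^i(60q_i)^{2k}\le2^{|s|}(2k)!\Bigl(\frac{60}\alpha\Bigr)^{2k}\frac{(\tau e^{4\alpha})^n}{1-\tau e^{4\alpha}}\, .
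\end{equation}
As $12(d-1)|\beta|\le\tau$, part (i) follows from \eqref{bbound} and \eqref{gevrey} with $n=0$. The $j$th plaquette used by a trajectory lies within distance $j$ of $s$. So $a^\Lambda_{i,k}(s)=a_{i,k}(s)$ for $i\le R$, and the difference is at most $b_{i,k}(s)$ in modulus for $i>R$. Part (iii) follows from \eqref{gevrey} with $n=\lfloor R\rfloor+1$.
\end{proof}

\section{Gauge-string duality}\label{duality}
The goal of this section is to prove part (ii) of Theorem \ref{maintheorem}. Throughout, $C$ denotes constants that depend only on $\tau$.

Work in the axial gauge, and let $\phi:=\phi^{A,\Omega}(s)$, where $\Omega_e$ is an arbitrary phase for each $e\in A$. It suffices to prove (ii) for $\phi$, since $\phi_{N,\Lambda}(s)$ is an average of such quantities.

Fix $\tau<\tau_1<\tau_2<\tau_3<1$, depending only on $\tau$, and let
\[
\mr:=\{\beta:\ |\Re\beta|<\tau_2\beta_0(d),\ |\Im\beta|<\eta\beta_0(d)\}\, .
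\]
Here $\eta=\eta(\tau)$ is so small that $\mr$ lies in the disc of radius $\tau_3\beta_0(d)$, and that Theorem \ref{conditioned} applies on $\mr$. Thus $\phi$ is holomorphic on $\mr$, and $|\phi|\le(3/2)^{|s|}$ there. We will prove (ii) for all $\beta$ in the closed rectangle
\[
\mr':=\{\beta:\ |\Re\beta|\le\tau_1\beta_0(d),\ |\Im\beta|\le\eta\beta_0(d)/2\}\, .
\]

Let $L$ be the number of integers $i\ge0$ with $60q_i\le N$. Then $4L>N/60-|s|$. Define
\[
P(\beta):=\sum_{i<L}\sum_{j\ge0}a^\Lambda_{i,j}(s)\beta^iN^{-2j}\, .
\]
We claim that $\phi-P$ vanishes to order at least $L$ at $0$. For $\Omega=I$ this is Lemma \ref{coefficients}. In general, a Taylor coefficient of order $i<L$ of the numerator or the denominator of $\phi$ is a sum of Haar integrals in which $|t(e)|\le|s|+i<N$ for every $e$. Such an integral vanishes unless $t(e)=0$ for all free edges, and then the phases cancel. So these coefficients do not depend on $\Omega$, which proves the claim.

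By \eqref{bbound}, $|P|\le(3/2)^{|s|}/(1-\tau_3)$ on $\mr$. Hence Lemma \ref{schwarz} gives $\theta\in[1/2,1)$, depending only on $\tau$, such that on $\mr'$,
\begin{equation}\label{tail}
|\phi-P|\le C(3/2)^{|s|}\theta^L\le C2^{|s|}\theta^{N/240}\le2^{|s|}C^{2k+1}(2k)!\,N^{-2k}\, .
\end{equation}
Here we used $\frac32\cdot2^{1/4}<2$, and $e^{-x}\le(2k)!\,x^{-2k}$ for $x>0$.

It remains to compare $P$ with the truncated series. We have
\[
P-\sum_{j<k}\frac{f^\Lambda_{2j}(s)}{N^{2j}}=\sum_{i<L}\sum_{j\ge k}a^\Lambda_{i,j}(s)\beta^iN^{-2j}-\sum_{i\ge L}\sum_{j<k}a^\Lambda_{i,j}(s)\beta^iN^{-2j}\, .
\]
In the first double sum $60q_i/N\le1$ and $j\ge k$. In the second, $60q_i/N>1$ and $j<k$. So in both of them,
\[
N^{-2j}\le(60q_i/N)^{2k}(60q_i)^{-2j}\, .
\]
By \eqref{bbound}, the difference is therefore at most
\[
N^{-2k}(3/2)^{|s|}\sum_{i\ge0}\tau_3^i(60q_i)^{2k}
\]
in modulus. Combining \eqref{gevrey}, with $\tau_3$ in place of $\tau$, and \eqref{tail} completes the proof of Theorem \ref{maintheorem}. \qed

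\section{Proofs of Corollaries \ref{arealaw} and \ref{massgap}}\label{corsec}
\begin{proof}[Proof of Corollary \ref{arealaw}]
Following Durhuus and Fr\"ohlich~\cite{df} and \cite{cns2}, we condition on all edges except those in one direction. Relabel the axes so that the long side of $l$ is parallel to the first axis and the short side to the last. Let $A$ be the set of edges parallel to the last axis. Then we may take $\nu=4(d-1)$, and $n(l)\le2\sqrt{\area(l)}$. By Theorem \ref{conditioned}, for every $\Omega$ the function $\phi^{A,\Omega}(l)$ is holomorphic and bounded by $(3/2)^{n(l)}$ on a rectangle containing the given interval of couplings. The rectangle is $1/(d-1)$ times one that depends only on $\tau$.

Take a unit square $[a,a+1]\times[h,h+1]$ of the $(x_1,x_d)$ plane that is enclosed by the projection of $l$. Multiply $g_e$ by $\zeta:=e^{2\pi i/N}$ for every free edge that goes from height $h$ to height $h+1$ and has $x_1\le a$. This preserves the Haar measure and multiplies $W_l$ by $\zeta^{\pm1}\ne1$. It leaves $W_p$ unchanged unless $p$ projects onto the chosen square. So $\int_\Gamma W_lW_{p_1}\cdots W_{p_i}\,dg=0$ unless each enclosed square is the projection of some $p_j$. Thus $\phi^{A,\Omega}(l)$ vanishes to order at least $\area(l)$ at $\beta=0$. By Lemma \ref{schwarz},
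\[
|\phi^{A,\Omega}(l)|\le(3/2)^{2\sqrt{\area(l)}}\,\theta^{\area(l)}\le Ce^{-\area(l)/C}\, .
\]
Averaging over $\Omega$ gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{massgap}]
The covariance is
\[
N^2\bigl(\phi_{N,\Lambda}(l,l')-\phi_{N,\Lambda}(l)\phi_{N,\Lambda}(l')\bigr)\, .
\]
In Section \ref{duality} we proved Theorem \ref{maintheorem}(ii) on the complex rectangle $\mr'$. Use it with $k=1$, together with the identity $f_0^\Lambda(l,l')=f_0^\Lambda(l)f_0^\Lambda(l')$ from Lemma \ref{coefficients}. This shows that the covariance is at most $C2^{|l|+|l'|}$ in modulus on $\mr'$. Fewer than $R$ plaquettes cannot connect $l$ to $l'$, so by \eqref{cumulant} the covariance vanishes to order at least $R$ at $0$. Apply Lemma \ref{schwarz} to the interior of $\mr'$ and the real interval $|\beta|\le\tau\beta_0(d)$.
\end{proof}

\section{Proof of Theorem \ref{optimal}}\label{optsec}
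\subsection*{Part (a)}
Splittings, mergers and inactions preserve the function $t$, and the other two operations add to it the contribution of one plaquette. So by Lemma \ref{parity}, a vanishing trajectory from $p$ has odd degree. Thus every $f^\Lambda_{2j}(p)$ is an odd function of $\beta$. Let $h(\beta)$ be the even part of $\phi_{N,\Lambda}(p)$. It suffices to show that $m:=\sup_{[-\beta_1,\beta_1]}|h|\ge e^{-cN}$.

A product of $n<N$ plaquette traces has a nonzero Haar integral only if $t\equiv0$, which forces $n$ to be even. So $Z_{N,\Lambda}$ is even modulo $\beta^N$, and $\int\tr(Q_p)e^{\beta S}dQ$ is odd modulo $\beta^{N-1}$. Since $N$ is odd, the coefficient of $\beta^{N-1}$ in $h$ is therefore
\[
\frac{(N/2)^{N-1}}{N(N-1)!}\sum_{p_1,\ldots,p_{N-1}}\int W_pW_{p_1}\cdots W_{p_{N-1}}\,dQ\, .
\]
In a nonzero term, $N$ divides every $t(e)$, and $t\not\equiv0$ by Lemma \ref{parity}. So all $N$ plaquettes traverse a common edge $e$. Distinct plaquettes through $e$ share no other edge. Applying the divisibility condition to another edge of $p$, we find that every $p_j$ equals $p$. The $N$th tensor power of $\cc^N$ contains exactly one copy of the trivial representation of $SU(N)$, so $\int W_p^N\,dQ=1$. The coefficient is thus $2^{1-N}N^{N-1}/N!\ge2^{1-N}$.

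Let $\rho_0:=1/(50(d-1))$. We may assume that $\beta_1\le\rho_0/4$. By Theorem \ref{zerofree}, $|h|\le6$ on the disc $|\beta|\le\rho_0$. By Cauchy's estimate and the two constants theorem,
\[
(\rho_0/4)^{N-1}\le\max_{|\beta|=\rho_0/2}|h|\le6(m/6)^\alpha\, .
\]
Here $\alpha>0$ is the minimum, over the circle $|\beta|=\rho_0/2$, of the harmonic measure of $[-\beta_1,\beta_1]$ in the slit disc. This proves (a).

\subsection*{Part (b)}
Consider the trajectories that go from $p$ to the doubled loop $pp$ and back $n$ times by deformations, and then to $\emptyset$. Each step has total absolute weight $|\beta|/2$ after summing over locations. So the sum over $\mx_0(p)$ does not converge absolutely when $|\beta|\ge2$.

Next we bound $\phi_{N,\Lambda}$ from below at $\beta=40/(d-1)$. A volume argument in real dimension $2N^2$ shows that $SU(N)$ is covered by at most $17^{2N^2}\le e^{6N^2}$ operator norm balls of radius $1/8$ with centers in $SU(N)$. So the set $\{\|Q-I\|\le1/8\}$ has Haar measure at least $e^{-6N^2}$. If all edge matrices lie in this set, then for every plaquette $p'$,
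\[
\Re\tr Q_{p'}=1-\tfrac12\|Q_{p'}-I\|_2^2\ge\tfrac78\, .
\]
Let $\Lambda$ be a cube with $n_1$ undirected edges and $n_2$ unit squares. Then
\[
\log Z_{N,\Lambda}(\beta)\ge N^2\bigl(\tfrac78\beta n_2-6n_1\bigr)\, .
\]
The function $\log Z_{N,\Lambda}$ is convex and vanishes at $0$, so its derivative at $\beta$ is at least $\beta^{-1}\log Z_{N,\Lambda}(\beta)$. The numbers $\phi_{N,\Lambda}(p')$ are real, by invariance under complex conjugation. Hence their average over all plaquettes is at least $\frac78-6n_1/(\beta n_2)$. As the cube grows, $n_1/n_2\to2/(d-1)$, and this bound tends to $0.575$. Since $|\phi_{N,\Lambda}|\le1$, a large enough cube contains a plaquette $p'$ as far from the boundary as we wish with $\phi_{N,\Lambda}(p')\ge1/2$. Moving $p'$ to $p$ by a lattice symmetry gives the required exhaustions.

Since $a_{0,0}(p)=0$, part (b) now follows from the next lemma, with $d_0$ chosen so that $5^{17}d^{3/4}\cdot40/(d-1)\le1/5$ for $d\ge d_0$.

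\begin{lmm}
For all $i\ge1$, $|a_{i,0}(p)|\le5^{17i}d^{3i/4}$.
\end{lmm}
\begin{proof}
For a closed path $w$, which may have backtracks, let $F(w):=f_0([w])$. We use the loop equation at a single location, as in \cite{cps, bcs}. If $w=ew'$, then
\begin{equation}\label{oneletter}
\begin{split}
F(ew')={}&\sum_{w'=ue^{-1}v}F(u)F(v)-\sum_{w'=uev}F(eu)F(ev)\\
&+\frac\beta2\sum_{p'=e^{-1}b}F(w'b)-\frac\beta2\sum_{p'=eb}F(ew'eb)\, ,
\end{split}
\end{equation}
where $p'$ ranges over plaquettes. To see this, take $\beta$ small and real, and evaluate the identity $\sum_a\int\partial_{e,a}(\Tr(X_aQ_w)e^{\beta S})\,dQ=0$ by \eqref{magic}. Divide by $N^2Z_{N,\Lambda}$, and let $N\to\infty$ and $\Lambda\uparrow\zz^d$, using Theorem \ref{maintheorem} and the multiplicativity of $f_0$. The only further term is $\frac\beta2F(w)\sum_{p'=eb}(F(p')-F(p'^{-1}))$. It vanishes because $F$ is real and $F(p'^{-1})=\overline{F(p')}$.

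Iterate \eqref{oneletter}, starting from $w=p$, until only empty paths remain. A term of order $\beta^i$ is described by a plane tree. Its leaves are empty paths, and its other nodes have types $1$ to $4$ according to the four sums in \eqref{oneletter}. There are $i$ nodes of types $3$ and $4$. The sum of $|w|-1$ over the pending nonempty paths starts at $3$. It increases by at most $4$ at a node of type $3$ or $4$, and decreases by at least $1$ at a node of type $1$ or $2$. So the iteration terminates, and the tree has at most $9i+7$ nodes. A tree is determined by listing the kinds of its nodes in prefix order, so there are at most $5^{9i+8}\le5^{17i}$ trees.

A tree determines the lengths of all the paths, from the leaves upwards, and hence the positions of all the splittings. A realization of the tree is a choice of plaquettes $p_1,\ldots,p_i$ at the nodes of types $3$ and $4$, taken in prefix order, for which all steps are valid. Each realization contributes $\pm2^{-i}$ to $a_{i,0}(p)$. It remains to show that a tree has at most $2^id^{3i/4}$ realizations. We may assume that it has at least one.

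Regard $p_0:=p,p_1,\ldots,p_i$ as abstract faces with labelled sides. Every side is eventually deleted together with one other side, at a node of type $1$ or $3$. This pairing depends only on the tree, and in any realization paired sides occupy the same undirected edge. Call a pair of opposite sides of a face an axis. The pairing joins the axes into cycles, which we call strips. In a realization, the sides in a strip are parallel edges, and consecutive ones differ by a unit translation. So each strip has an even number of axes. A strip with two axes consists of two distinct faces that occupy the same unit square.

Choose $p_1,\ldots,p_i$ in order. The tree and the earlier choices determine the directed edge at which $p_j$ is attached. So $p_j$ is determined by the signed direction of its other axis, which we call transverse. There are at most $2d$ choices. There are at most two if the strip of the transverse axis meets an earlier face. There is at most one if $p_j$ is the later face of a strip with two axes. Call $p_j$ new if neither of these cases occurs.

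The transverse axes of the new faces lie in distinct strips that avoid $p_0$. Suppose that $x$ of these strips have two axes and $y$ have at least four. Then $2x+4y\le2i$. Each of the $x$ short strips contains a later face, which is not new, and a face lies in only two strips. So $\frac32x+y\le i$. Consequently
\[
x+y=\tfrac18(2x+4y)+\tfrac12\bigl(\tfrac32x+y\bigr)\le\tfrac34i\, ,
\]
and the number of realizations is at most $2^id^{x+y}\le2^id^{3i/4}$.
\end{proof}

\subsection*{Part (c)}
We may assume that $p$ is the unit square at the origin in the first two coordinate directions. Call the third direction vertical. For $h\ge2$, let $\Lambda^h:=[1-h,h-1]^d\cap\zz^d$. Let $p^h$ be the translate of $p$ to height $h$, and let $\tilde\Lambda^h$ be $\Lambda^h$ together with the vertices of $p^h$. We claim that
\begin{equation}\label{column}
f_0^{\tilde\Lambda^h}(p)-f_0^{\Lambda^h}(p)=(\beta/2)^{4h+1}+O(\beta^{4h+2})\, .
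\end{equation}

Consider a nonzero term of \eqref{cumulant}, with $m=1$ and $l_1=p$, that occurs for $\tilde\Lambda^h$ but not for $\Lambda^h$. Let $\Sigma$ be the set of unit squares that it involves, including $p$. Then $\Sigma$ is connected through shared edges. Each edge of a square in $\Sigma$ lies in a second square of $\Sigma$, because otherwise the trace around that square would be independent of all the other traces. It follows that $p^h\in\Sigma$. It also follows that in each of the $h$ slabs between $p$ and $p^h$, the vertical squares of $\Sigma$ project to a nonempty subgraph of $\zz^{d-1}$ without vertices of degree one. Such a graph has at least four edges. So $|\Sigma|\ge4h+2$, and $i\ge4h+1$.

If $i=4h+1$, then $p$ and $p^h$ are the only squares of $\Sigma$ that are not vertical. Working down from the top, we see that $\Sigma$ is the boundary of the column between them, with each square occurring once. For $N\ge3$, only the coherent orientation contributes. Every proper subfamily has an edge that occurs once, so the cumulant equals the moment. Each edge contributes a factor $1/N$ to the moment, and each vertex a factor $N$. So by Euler's formula the moment is $N^{-4h}$. Thus the coefficient of $\beta^{4h+1}$ in $\phi_{N,\tilde\Lambda^h}(p)-\phi_{N,\Lambda^h}(p)$ is $2^{-4h-1}$, and the lower coefficients vanish. Letting $N\to\infty$ in Lemma \ref{coefficients} proves \eqref{column}.

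The left side of \eqref{column} is analytic for $|\beta|<\beta_0(d)$. So for all but countably many such $\beta$, it is nonzero for every $h$. For each $h$ we can then choose $\Lambda\in\{\Lambda^h,\tilde\Lambda^h\}$ with $f_0^\Lambda(p)\ne f_0(p)$. These sets increase with $h$. Let $\Lambda_N$ run through them, staying at the $h$th set until $N^2|f_0^{\Lambda_N}(p)-f_0(p)|\ge h$. By Theorem \ref{maintheorem}(ii), $N^2(\phi_{N,\Lambda_N}(p)-f_0^{\Lambda_N}(p))$ is bounded. This proves (c). \qed

\begin{thebibliography}{99}

\bibitem{bhatia} R.~Bhatia, \emph{Matrix analysis}, Springer, New York, 1997.

\bibitem{bcs} J.~Borga, S.~Cao and J.~Shogren-Knaak, \emph{Surface sums for lattice Yang--Mills in the large-$N$ limit}, arXiv:2411.11676.

\bibitem{cns1} S.~Cao, R.~Nissim and S.~Sheffield, \emph{Expanded regimes of area law for lattice Yang--Mills theories}, arXiv:2505.16585.

\bibitem{cns2} S.~Cao, R.~Nissim and S.~Sheffield, \emph{Dynamical approach to area law for lattice Yang--Mills}, arXiv:2509.04688.

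\bibitem{cps} S.~Cao, M.~Park and S.~Sheffield, \emph{Random surfaces and lattice Yang--Mills}, arXiv:2307.06790.

\bibitem{chatterjee} S.~Chatterjee, \emph{Rigorous solution of strongly coupled $SO(N)$ lattice gauge theory in the large $N$ limit}, Comm. Math. Phys. \textbf{366} (2019), 203--268.

\bibitem{cj} S.~Chatterjee and J.~Jafarov, \emph{The $1/N$ expansion for $SO(N)$ lattice gauge theory at strong coupling}, arXiv:1604.04777.

\bibitem{cgm} B.~Collins, A.~Guionnet and E.~Maurel-Segala, \emph{Asymptotics of unitary and orthogonal matrix integrals}, Adv. Math. \textbf{222} (2009), 172--215.

\bibitem{dps} J.-M.~Drouffe, G.~Parisi and N.~Sourlas, \emph{Strong coupling phase in lattice gauge theories at large dimension}, Nuclear Phys. B \textbf{161} (1979), 397--416.

\bibitem{df} B.~Durhuus and J.~Fr\"ohlich, \emph{A connection between $\nu$-dimensional Yang--Mills theory and $(\nu-1)$-dimensional, non-linear $\sigma$-models}, Comm. Math. Phys. \textbf{75} (1980), 103--151.

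\bibitem{gw} D.~J. Gross and E.~Witten, \emph{Possible third-order phase transition in the large-$N$ lattice gauge theory}, Phys. Rev. D \textbf{21} (1980), 446--453.

\bibitem{gn} A.~Guionnet and J.~Novak, \emph{Asymptotics of unitary multimatrix models: the Schwinger--Dyson lattice and topological recursion}, J. Funct. Anal. \textbf{268} (2015), 2851--2905.

\bibitem{jafarov} J.~Jafarov, \emph{Wilson loop expectations in $SU(N)$ lattice gauge theory}, arXiv:1610.03821.

\bibitem{klauder} J.~R. Klauder, \emph{Stochastic quantization}, Acta Phys. Austriaca Suppl. \textbf{25} (1983), 251--281.

\bibitem{lemoine} T.~Lemoine, \emph{The heat-kernel master field on $\zz^d$ at strong coupling}, arXiv:2606.28945.

\bibitem{mm} Yu.~M. Makeenko and A.~A. Migdal, \emph{Exact equation for the loop average in multicolor QCD}, Phys. Lett. B \textbf{88} (1979), 135--137.

\bibitem{nissim} R.~Nissim, \emph{$U(N)$ lattice Yang--Mills in the 't Hooft regime}, arXiv:2510.22788.

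\bibitem{novak} J.~Novak, \emph{On the complex asymptotics of the HCIZ and BGW integrals}, arXiv:2006.04304.

\bibitem{os} K.~Osterwalder and E.~Seiler, \emph{Gauge field theories on a lattice}, Ann. Physics \textbf{110} (1978), 440--471.

\bibitem{parisi} G.~Parisi, \emph{On complex probabilities}, Phys. Lett. B \textbf{131} (1983), 393--395.

\bibitem{sss} E.~Seiler, D.~Sexty and I.-O. Stamatescu, \emph{Gauge cooling in complex Langevin for lattice QCD with heavy quarks}, Phys. Lett. B \textbf{723} (2013), 213--216.

\bibitem{ssz} H.~Shen, S.~A. Smith and R.~Zhu, \emph{A new derivation of the finite $N$ master loop equation for lattice Yang--Mills}, Electron. J. Probab. \textbf{29} (2024).

\bibitem{szz} H.~Shen, R.~Zhu and X.~Zhu, \emph{A stochastic analysis approach to lattice Yang--Mills at strong coupling}, Comm. Math. Phys. \textbf{400} (2023), 805--851.

\bibitem{thooft} G.~'t Hooft, \emph{A planar diagram theory for strong interactions}, Nuclear Phys. B \textbf{72} (1974), 461--473.

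\bibitem{wilson} K.~G. Wilson, \emph{Confinement of quarks}, Phys. Rev. D \textbf{10} (1974), 2445--2459.

\end{thebibliography}

\end{document}
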